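\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{const}[thm]{Construction}
\newtheorem{recoll}[thm]{Recollection}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ul}{\underline}
\newcommand{\KR}{\mathrm{KR}}
\newcommand{\kr}{\mathrm{kr}}
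\newcommand{\GW}{\mathrm{GW}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\THR}{\mathrm{THR}}
\newcommand{\TCR}{\mathrm{TCR}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\bKR}{\mathbf{KR}}
\newcommand{\KGL}{\mathbf{KGL}}
\newcommand{\KQ}{\mathbf{KQ}}
\newcommand{\KW}{\mathbf{KW}}
\newcommand{\kw}{\mathbf{kw}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\MZ}{\mathbf{M}\mathbb{Z}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cofib}{\mathrm{cofib}}
\newcommand{\Lan}{\mathrm{Lan}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\vcd}{\mathrm{vcd}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\lis}{\mathrm{lis}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\gs}{\mathrm{gs}}
\newcommand{\sym}{\mathrm{s}}
\newcommand{\colim}{\mathop{\mathrm{colim}}}

\begin{document}

\title{A Motivic Filtration on Real $K$-Theory of Singular Schemes}
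\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We refine the motivic filtration of Elmanto-Morrow and Bouis from algebraic $K$-theory to real $K$-theory. This gives an Atiyah-Hirzebruch spectral sequence from motivic cohomology to the classical hermitian $K$-groups of schemes which may be singular or non-reduced, and on which $2$ need not be invertible. For henselian local rings of residue characteristic $p$, including perfectoid ones, we describe real $K$-theory by syntomic cohomology without using a real cyclotomic trace.
\end{abstract}
\maketitle

\section{Introduction}

This article is about real $K$-theory $\KR$, the $\Z/2$-spectrum which combines algebraic $K$-theory, hermitian $K$-theory, and $L$-theory. Its foundations no longer require $2$ to be invertible, see \cite{CDH2}, \cite{CDH3}, \cite{CDH4}, \cite{CHN}, and \cite{HS}. Much is also known about its approximations $\THR$ and $\TCR$, see e.g.\ \cite{AKQ}, \cite{DMP}, \cite{HP}, and \cite{Par}. We construct a motivic filtration for real $K$-theory itself.

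\medskip

Two lines of work lead to this problem.

First, Hornbostel and Park \cite{HP} computed $\THR$ of perfectoid rings. From this, Park \cite{Par} obtained a filtration on $\TCR(A;\Z_p)$ for quasisyntomic rings $A$ whose graded pieces are $\Sigma^{n+n\sigma}\iota\Z_p(n)(A)$. Here $\Z_p(n)$ is the syntomic cohomology of \cite{BMS19}, $\sigma$ is the sign representation, and $\iota$ is the derived constant Mackey functor. A main purpose of these results is to compute hermitian $K$-theory. The route proposed in \cite{HP} needs a real cyclotomic trace satisfying real versions of the theorems of Dundas-Goodwillie-McCarthy and Clausen-Mathew-Morrow. Harpaz, Nikolaus, and Shah have announced the trace and the first of these theorems, and the applications to $\KR$ in \cite{Par} are conditional on their work.

Second, the filtration of \cite{BMS19} is now known to be the $p$-adic \'etale part of an integral filtration. Elmanto-Morrow \cite{EM}, Kelly-Saito \cite{KS}, and Bouis \cite{Bou24}, \cite{Bou25} extended the motivic complexes $\Z(n)$ and the motivic filtration on $K$-theory to singular schemes. On the hermitian side there are the slice computations of \cite{RO}, \cite{Bac17}, \cite{ARO}, \cite{Bac22}, and \cite{KRO}. These concern the $\A^1$-invariant theory, which does not distinguish $\Z/4$ from $\F_2$.

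\medskip

Our main results are as follows. We call a quasi-compact quasi-separated (qcqs) scheme $X$ \emph{admissible} if
\begin{enumerate}
\item $X$ has finite valuative dimension,
\item the Frobenius of $X\otimes\F_2$ is finite, and
\item the virtual cohomological dimension $\vcd_2(F):=\mathrm{cd}_2F(\sqrt{-1})$ is bounded as $F$ runs over the residue fields of $X$ of characteristic different from $2$.
\end{enumerate}
All schemes of finite type over $\Z$, over $\Z_p$, or over an algebraically or real closed field are admissible. We call $X$ \emph{non-real} if $-1$ is a sum of squares in each residue field. We write $\GW^{[r]}_i(X)$ for the $r$-shifted Grothendieck-Witt groups of genuine symmetric forms. For a ring and $r=0,2,4$, these are the classical $K$-groups of symmetric, symplectic, and quadratic forms. We put $e(r):=\max(0,r-2)$.

\begin{thm}[see Theorem \ref{main}]\label{intro1}
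For every qcqs scheme $X$ there is a natural $\Z/2$-spectrum $\KR^{\mot}(X)$ with a complete descending filtration whose graded pieces are
\[
\gr^n\KR^{\mot}(X)\simeq\Sigma^{n+n\sigma}\iota\Z(n)(X),\qquad n\geq0.
\]
If $X$ is admissible, then its underlying filtered spectrum is $K(X)$ with the motivic filtration. If $X$ is admissible and non-real, then there are natural isomorphisms
\[
\GW_i^{[r]}(X)\cong\pi_i\big(\Sigma^{r-r\sigma}\KR^{\mot}(X)\big)^{\Z/2}
\]
for all $r\in\Z$ and $i\geq e(r)$. For every admissible $X$, the same holds with $\Z/2^\nu$-coefficients for $i>e(r)$.
\end{thm}

For $r=0$, this is a spectral sequence which computes $\GW_i(X)$, $i\geq0$, from the groups
\[
\bigoplus_{0\leq2j<n}H^{n+2j-i}(X,\Z/2(n))\ \oplus\
\begin{cases}H^{2n-i}(X,\Z(n))&\text{if $n$ is even},\\0&\text{if $n$ is odd}.\end{cases}
\]
Its topological model is Dugger's spectral sequence for Atiyah's $K\mathbb{R}$-theory \cite{Dug}. One consequence is a hermitian version of the pro-cdh descent theorem of Kerz-Strunk-Tamme \cite{KST}, see Corollary \ref{procdh}.

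The next result gives the description of real $K$-theory by syntomic cohomology for which the real trace was wanted.

\begin{thm}[see Theorem \ref{padic}]\label{intro2}
Let $A$ be a henselian local ring with perfect residue field of characteristic $p$. If $p=2$, assume that the Frobenius of $A/2$ is finite. Then the $p$-completion of $\tau_{\geq0}\KR(A)$ has a natural complete filtration with
\[
\gr^0\simeq\rH\ul{\Z_p}
\qquad\text{and}\qquad
\gr^n\simeq\Sigma^{n+n\sigma}\iota\Z_p(n)(A)\quad\text{for }n\geq1.
\]
\end{thm}

The essential case is $p=2$. It follows that if $A$ is moreover perfectoid and its $p$-adic $K$-theory is even, then its connective $p$-adic real $K$-theory is very even, as $\THR(A;\Z_p)$ is by \cite{HP}. We also obtain the equivariant slices for $\Z/p^e$, which were computed conditionally in \cite{Par}. See Corollary \ref{slicescor} for both.

\medskip

For smooth schemes, our filtration is an equivariant form of the slice computations cited above. We derive it from the work of Calm\`es-Harpaz-Nardin \cite{CHN}, Schlichting \cite{Sch}, and Bachmann \cite{Bac22}. To reach singular schemes we use left Kan extension and pro-cdh sheafification, as \cite{EM}, \cite{KS}, and \cite{Bou25} do for $K$-theory. Hoyois and Land \cite{HL} showed that hermitian $K$-theory is locally left Kan extended from smooth schemes.

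Two steps have no counterpart for $K$-theory. The first is convergence. The $n$th step of the motivic filtration on $K$-theory is locally $n$-connective, and left Kan extension preserves this. In the real case, $\pi_0$ of the geometric fixed points of the $n$th step is the power $I^n$ of the fundamental ideal for a field, so there is no such estimate. Proposition \ref{dyadic}, the main point of the article, provides a substitute in residue characteristic $2$. Its proof combines a bound for syntomic cohomology with the Arason-Pfister Hauptsatz. The second is that we do not have pro-cdh descent for hermitian $K$-theory as an input. We replace it by the truncation estimate of Lemma \ref{comparison}.

We only consider schemes with the trivial involution. We do not discuss products, and we do not construct a map to $\TCR$. Remark \ref{sharp} shows that some restrictions on the degrees and on $X$ are necessary.

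\medskip

All rings are commutative. We follow the notation of \cite{HP}, including homological indexing. A spectrum is \emph{$m$-connective} (resp.\ \emph{$m$-truncated}) if $\pi_i=0$ for $i<m$ (resp.\ $i>m$). Quotients of spectra and complexes are cofibers.

A presheaf on qcqs schemes is \emph{finitary} if it sends cofiltered limits with affine transition maps to colimits. We sheafify on schemes of finite type over $\Z$ and then take the finitary extension. Similarly, functors on smooth algebras are extended to ind-smooth algebras by filtered colimits. ``Smooth'' means smooth over $\Z$ if no base is specified. The Nisnevich topos of a qcqs scheme of Krull dimension $d$ has homotopy dimension at most $d$ \cite{CM}. In particular, equivalences and truncatedness of finitary Nisnevich sheaves can be tested on henselian local rings.

\section{Mackey functors and real $K$-theory}

\begin{recoll}\label{mackey}
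For a presentable stable $\infty$-category $\cC$, let $\cC^{\Z/2}$ be the $\infty$-category of $\cC$-valued Mackey functors for $\Z/2$. For spectra this is the $\infty$-category of genuine $\Z/2$-spectra. An object $Y$ has an underlying object $i^*Y$, fixed points $Y^{\Z/2}$, and geometric fixed points
\[
\Phi Y:=\cofib(Y_{h\Z/2}\to Y^{\Z/2}).
\]
Exact functors act valuewise and commute with $\Sigma^\sigma$. Colimit preserving functors also commute with $\Phi$. The functor $\Phi$ has a right adjoint $Q\mapsto\widetilde Q$, where $i^*\widetilde Q=0$ and $\widetilde Q^{\Z/2}=\Phi\widetilde Q=Q$.

For $M\in\rD(\Z)$, the $\Z/2$-spectrum $\iota M$ is the Mackey functor $T\mapsto\ul{\Z}(T)\otimes_\Z M$. For a $\Z/2$-spectrum $Y$ we put
\[
\Psi Y:=\fib(Y^{\Z/2}\to Y^{h\Z/2}).
\]
The functor $\Psi$ preserves limits. It vanishes on induced objects, so $\Psi\Sigma^\sigma\simeq\Psi$.
\end{recoll}

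\begin{lem}\label{bredon}
Let $M\in\rD(\Z)$ and $Y:=\Sigma^{n+n\sigma}\iota M$.
\begin{enumerate}
\item[\textup{(1)}] We have $\Phi Y\simeq\bigoplus_{j\geq0}M/2[n+2j]$.
\item[\textup{(2)}] If $n\geq r-2$, then $(\Sigma^{r-r\sigma}Y)^{\Z/2}$ is the sum of the complexes $M/2[n+r+2j]$ for $0\leq2j<n-r$, together with $M[2n]$ if $n-r$ is even.
\item[\textup{(3)}] If $M$ is $(-n-1)$-truncated, then $\Psi Y$ is $(-3)$-truncated.
\end{enumerate}
\end{lem}
\begin{proof}
The functors of $M$ in (1) and (2) are given by tensoring with their value at $\Z$, and this value is the sum of its shifted homology groups. So both claims follow from the Bredon homology of the spheres $S^{m\sigma}$, $m\geq-2$, with coefficients in $\ul\Z$. For (3), $\Psi\iota M$ is the fiber of $M\to M^{B\Z/2}$, i.e.\ the desuspension of the reduced cochains of $B\Z/2$ with values in $M$. It is $(-n-3)$-truncated, and $\Psi Y\simeq\Sigma^n\Psi\iota M$.
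\end{proof}

\begin{recoll}\label{KR}
Let $\KR(X)$ be the Karoubi-localizing real $K$-theory of perfect complexes on $X$ with the genuine symmetric Poincar\'e structure. Let $\KR^{\sym}(X)$ be the version for the homotopy symmetric structure. We need the following facts.
\begin{enumerate}
\item $\KR$ is a finitary Nisnevich sheaf, and $i^*\KR=K$ is nonconnective $K$-theory \cite{CDH4}, \cite{CHN}. Shifting any Poincar\'e structure changes real $K$-theory by $\Sigma^{1-\sigma}$ \cite{CDH2}. Thus $\GW^{[r]}=(\Sigma^{r-r\sigma}\KR)^{\Z/2}$.
\item For a ring $A$, let $\KR'(A)$ be the real $K$-theory of \cite{CDH2}, which has $i^*\KR'(A)=\tau_{\geq0}K(A)$ and $\Phi\KR'(A)=L^{\gs}(A)$. The map $\KR'(A)\to\KR(A)$ becomes an equivalence after applying $\Psi$. This is Karoubi cofinality \cite{CDH4}, \cite[section 2.3]{CHN}.
\item The spectrum $\tau_{\geq0}\GW^{[0]}(A)$ is the group completion of the groupoid of unimodular symmetric bilinear forms over $A$ \cite{HS}.
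\item For a local ring $A$ we have $L^{\gs}_{-1}(A)=L^{\gs}_{-2}(A)=0$ \cite[Lemma 2.1]{Sch}. If $A$ is smooth over $\Z$ or a field, then $L^{\gs}_i(A)\to L^{\sym}_i(A)$ is an isomorphism for $i\geq-1$ \cite[Theorem 1.1]{Sch}.
\end{enumerate}
\end{recoll}

\begin{df}
Let $\kr$ be the connective cover of $\KR$ in Nisnevich sheaves of $\Z/2$-spectra. Thus $\kr(A)=\tau_{\geq0}\KR(A)$ for every henselian local ring $A$.
\end{df}

\begin{lem}\label{cover}
For every qcqs scheme $X$, the cofiber of $(\Sigma^{r-r\sigma}\kr(X))^{\Z/2}\to\GW^{[r]}(X)$ is $(e(r)-1)$-truncated.
\end{lem}
\begin{proof}
We may replace $X$ by a henselian local ring $A$. By Recollection \ref{KR}(2), the cofiber of $\Sigma^{r-r\sigma}\KR'(A)\to\Sigma^{r-r\sigma}\KR(A)$ has the homotopy fixed points of $\tau_{<0}K(A)$ as its fixed points. These are $(-1)$-truncated. In particular $\kr(A)=\tau_{\geq0}\KR'(A)$, and the cofiber of $\kr(A)\to\KR'(A)$ is $\widetilde Q$ with $Q=\tau_{<0}L^{\gs}(A)$. Finally, $(\Sigma^{r-r\sigma}\widetilde Q)^{\Z/2}=\Sigma^rQ$ is $(r-3)$-truncated by Recollection \ref{KR}(4).
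\end{proof}

\section{Recollection on motivic and syntomic cohomology}

Let $S$ be $\Spec(\Z)$ or the spectrum of a perfect field. For $E\in\SH(S)$, let $\omega E$ be the sheaf of spectra $X\mapsto E(X)$ on smooth $S$-schemes which $E$ represents. We write $\G^n$ for the $n$th smash power of $(\G_m,1)$, and $f_n$, $s_n$ for Voevodsky's effective covers and slices. An \emph{$n$-slice} is an $n$-effective $E$ with $f_{n+1}E=0$. The last condition means $\omega(\G^{-n-1}\wedge E)=0$, and it is stable under colimits and extensions. The homotopy $t$-structure is generated by all $\G^n\wedge\Sigma^\infty_+X$, so $\G\wedge-$ is $t$-exact. Truncations and effective covers commute with essentially smooth base change. We write $x\colon\Spec(\F_p)\to\Spec(\Z)$ for a closed point.

\begin{recoll}\label{SH}
\leavevmode
\begin{enumerate}
\item Over a perfect field, $E$ is $m$-connective (resp.\ $m$-truncated) if and only if all $(\G^n\wedge E)(F)$ are, where $F$ runs over the finitely generated field extensions \cite{Mor}. If $E$ is connective, then so are its values on essentially smooth henselian local schemes. Over an infinite field this extends to essentially smooth semilocal schemes \cite{CHK}. The functors $f_n$ preserve connective objects \cite[Proposition 4]{Bac17}.
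\item If $E\in\SH(\Z)$ is connective, then $E(B)$ is $(-1)$-connective for every ind-smooth henselian local ring $B$ \cite{SS}, \cite{Dru}.
\item Spitzweck's spectrum $\MZ$ is stable under base change, and $\omega(\G^n\wedge\MZ)=\Z(n)^{\cl}[n]$ is given by Bloch's cycle complexes \cite{Spi}. It has connective values on ind-smooth local rings \cite{Gei}. Over $S$ we have $s_0(\mathbf 1)\simeq s_0\KGL\simeq\MZ$, and $f_n\KGL$ is $n$-connective \cite{Lev}, \cite{Bac22}.
\item There is a natural purity map $\Sigma^{-1}\G^{-1}\wedge x^*E\to x^!E$ for $E\in\SH(\Z)$ \cite{DJK}. We call $E$ \emph{pure} if this is an equivalence. Pure spectra are closed under colimits, extensions, shifts, and twists. The spectra $\KGL$ and $\KQ$ are pure \cite{DJK}, \cite{CHN}. So is $\MZ$: the module $x^!\MZ$ is freely generated by the class of the divisor $(p)$ \cite[section 7]{Spi}, and the purity map is multiplication by this class.
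\end{enumerate}
\end{recoll}

\begin{recoll}\label{fieldfacts}
Let $k$ be a perfect field and $F/k$ a field extension.
\begin{enumerate}
\item Let $\widehat\Delta^m_F$ be the semilocalization of the algebraic $m$-simplex at its vertices. If $k$ is infinite and $F$ is finitely generated, then $(s_0E)(F)\simeq|E(\widehat\Delta_F^\bullet)|$ naturally in $E\in\SH(k)$ \cite{Lev}, \cite{BF}. These values detect equivalences of $0$-slices.
\item Let $\bW$ be the homotopy module of unramified Witt groups. For $n\geq0$, the spectrum $(f_n\bW)(F)$ is connective, and $\pi_0(f_n\bW)(F)=I^n(F)\subset W(F)$. If $\operatorname{char}k\neq2$, there is a map $f_n\bW\to\G^n\wedge\MZ/2$ inducing isomorphisms
\[
\pi_i(f_n\bW)(F)\cong H^{n-i}(F,\Z/2(n))\qquad(i>0),
\]
see \cite[Theorem 17]{Bac17}. If $\operatorname{char}k=2$, the higher homotopy groups vanish, since the homotopy module of Witt $K$-theory is effective \cite[Theorem 4.1]{Ber}.
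\end{enumerate}
\end{recoll}

\begin{recoll}\label{bouis}
Let $\Z(n)^{\lis}$ and $\Fil_n^{\lis}K$ be the Nisnevich sheafifications of the left Kan extensions of $\Z(n)^{\cl}$ and $\omega f_n\KGL$ from smooth algebras to all rings. The following is due to Bouis \cite{Bou24}, \cite{Bou25}, and to Elmanto-Morrow \cite{EM} in equal characteristic.
\begin{enumerate}
\item $K$-theory of qcqs schemes has an $\N$-indexed filtration $\Fil_\bullet^{\mot}K$ by finitary Nisnevich sheaves, with graded pieces $\Z(n)[2n]$. It is complete on schemes of finite valuative dimension. The canonical map $\Fil_0^{\lis}K\to K$ refines to a filtered map, which induces maps $\Z(n)^{\lis}\to\Z(n)$.
\item For a henselian local ring $A$, we have $\Z(n)^{\lis}(A)\simeq\tau_{\geq-n}\Z(n)(A)$.
\item On noetherian schemes, $\Z(n)$ is the sheafification of $\Z(n)^{\lis}$ for the pro-cdh topology of \cite{KS}.
\end{enumerate}
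\end{recoll}

\begin{recoll}\label{syn}
For an animated ring $A$, let $\Z_p(n)(A)$ be the syntomic cohomology of its $p$-completion. The functor $\Z_p(n)/p^\nu$ preserves sifted colimits \cite[section 5]{AMMN}, \cite[section 7.4]{BL}. If $B$ is ind-smooth and henselian local with residue field $k$ of characteristic $p$, then
\begin{equation}\label{synseq}
\Z(n)^{\cl}(B)/p^\nu\to\Z_p(n)(B)/p^\nu\to H^1_{\text{\'et}}(k,W_\nu\Omega^n_{\log})[-n-1]
\end{equation}
is a natural cofiber sequence. Indeed, the first term is $\tau_{\geq-n}$ of the second by \cite{Gei} and \cite{BM}, and the remaining truncation only depends on $k$ by \cite[Theorem 5.2]{AMMN}. The third term vanishes if $\Omega_k^n=0$.
\end{recoll}

\begin{lem}\label{synbound}
Let $A$ be an animated ring such that $\Omega^1_{\pi_0(A)/p}$ is generated by $c$ elements. Then $\Z_p(n)(A)/p$ is $(-c-2)$-connective for every $n$.
\end{lem}
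\begin{proof}
Put $\bar A:=A\otimes^{\LL}\F_p$, and choose a map $\bar A^c\to\LL_{\bar A/\F_p}$ with $1$-connective cofiber $M$. Then $\wedge^a\LL_{\bar A/\F_p}$ has a finite filtration with graded pieces $\wedge^{a-b}(\bar A^c)\otimes\wedge^bM$. Such a piece is $b$-connective, and it vanishes unless $b\geq a-c$. Hence $(\wedge^a\LL_{A/\Z})[-a]/p$ is $(-c)$-connective for all $a$.

By \cite[Remark 5.5.8]{BL}, each graded piece of the Nygaard filtration on the absolute prismatic cohomology of $A$ is the fiber of a map between finite extensions of the $p$-completed complexes $(\wedge^a\LL_{A/\Z})[-a]$. So it is $(-c-1)$-connective modulo $p$. By Mittag-Leffler, the same holds for each step of the completed Nygaard filtration, with any Breuil-Kisin twist. The complex $\Z_p(n)(A)$ is the fiber of a map between two such steps.
\end{proof}

The next lemma uses the argument of Gillet-Levine \cite{GL} in the henselian form of \cite{SS}.

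\begin{lem}\label{injective}
Let $B$ be an ind-smooth henselian local ring of residue characteristic $p$, and let $E\in\SH(\Z)$. Then $B$ and $B/p$ are domains, and the maps
\[
\pi_*E(B[1/p])\to\pi_*E(\Frac(B)),\qquad
\pi_*(x^!E)(B/p)\to\pi_*(x^!E)(\Frac(B/p))
\]
are injective.
\end{lem}
\begin{proof}
Assume first that $B$ is the henselization of a smooth algebra at a prime. It suffices to show that $\pi_*G(B)\to\pi_*G(B[1/f])$ is injective for every $\A^1$-invariant Nisnevich sheaf $G$ and every non-unit $f\notin pB$. Indeed, we may apply this to $X\mapsto E(X[1/p])$ and $X\mapsto(x^!E)(X_{\F_p})$, and take the colimit over $f$.

Lift a separating transcendence basis of the residue field and a regular system of parameters of $B/p$. This writes $B=V[t_1,\ldots,t_d]^h_{(p,t)}$ for an ind-smooth henselian discrete valuation ring $V$. After a substitution $t_j\mapsto t_j+t_d^{N_j}$ for $j<d$, we have $f\notin(p,t_1,\ldots,t_{d-1})$. Put $T:=V[t_1,\ldots,t_{d-1}]^h_{(p,t)}$. Then $Z:=\Spec(B/f)$ is finite over the henselian ring $T$, and it is a closed subscheme of $\A^1_T$ by Nakayama's lemma. Its only closed point is the origin. By excision, the map $G_Z(B)\to G(B)$ forgetting supports factors through $G_Z(\A^1_T)\to G(\A^1_T)$. The latter map is null, because the section $t_d=1$ misses $Z$ and induces an equivalence $G(\A^1_T)\simeq G(T)$. This proves the claim.

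In general, $B$ is a filtered colimit of rings $B_\alpha$ as above, so $B$ and $B/p$ are domains. The field $\Frac(B)$ is the colimit of the localizations of $B_\alpha$ at $\ker(B_\alpha\to B)$, and these lie between $B_\alpha[1/p]$ and $\Frac(B_\alpha)$. Hence the first map is a filtered colimit of injections. The same argument applies to $B/p$.
\end{proof}

\section{Real $K$-theory of smooth schemes}

\begin{const}\label{motivicKR}
To a Karoubi-localizing functor on Poincar\'e $\infty$-categories, \cite{CHN} functorially associates a $\PP^1$-spectrum over $S$. Its $n$th term is the value of the functor on the $n$-shifted homotopy symmetric structure. Applying this to real $K$-theory, we obtain $\bKR\in\SH(S)^{\Z/2}$ with
\[
\omega\bKR=\KR^{\sym},\qquad i^*\bKR=\KGL,\qquad\bKR^{\Z/2}=\KQ,\qquad\Phi\bKR=\KW.
\]
Here $\KW$ represents $L^{\sym}$. These spectra are stable under base change \cite{CHN}. Recollection \ref{KR}(1) gives $\PP^1\wedge\bKR\simeq\Sigma^{1-\sigma}\bKR$. We set
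\[
\kw:=\tau_{\geq0}\KW,\qquad\bKR^c:=\fib\big(\bKR\to\widetilde{\tau_{<0}\KW}\big).
\]
Thus $i^*\bKR^c=\KGL$ and $\Phi\bKR^c=\kw$. The autoequivalence $\G\wedge\Sigma^\sigma$ acts on geometric fixed points by the $t$-exact functor $\G\wedge-$. Hence the periodicity of $\bKR$ induces an equivalence
\begin{equation}\label{bott}
\G\wedge\Sigma^\sigma\bKR^c\simeq\bKR^c.
\end{equation}
\end{const}

\begin{lem}\label{zerospace}
The sheaf $\omega\bKR^c$ is the restriction of $\kr$ to smooth $S$-schemes. If $B$ is henselian local and ind-smooth over $S$, then $\kw(B)$ is connective and $(\tau_{<0}\KW)(B)$ is $(-2)$-truncated.
\end{lem}
\begin{proof}
All values of $\tau_{<0}\KW$ are $(-1)$-truncated by the definition of the $t$-structure. Hence $\pi_{-1}\kw(B)$ injects into $L^{\sym}_{-1}(B)$, which vanishes by Recollection \ref{KR}(4). Together with Recollection \ref{SH}(1),(2), this gives $\kw(B)=\tau_{\geq0}L^{\sym}(B)$ and the second claim. Since $K(B)$ is connective, $\omega\bKR^c$ is the connective cover of the sheaf $\KR^{\sym}$. By Recollection \ref{KR}(4), the map $\KR(B)\to\KR^{\sym}(B)$ is an equivalence on connective covers.
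\end{proof}

\begin{lem}\label{basechange}
The base change map $x^*\bKR^c_\Z\to\bKR^c_{\F_p}$ is an equivalence.
\end{lem}
\begin{proof}
The map exists since $x^*$ preserves connective objects. We only need to consider $x^*\kw_\Z\to\kw_{\F_p}$. The pullback of a $\PP^1$-spectrum is obtained by pulling back its terms and stabilizing, so it suffices to show that the map is an equivalence termwise. By Lemma \ref{zerospace}, on the $n$th terms it is the $n$-fold suspension of the canonical map
\[
x^*(\Phi\kr|_{\mathrm{Sm}_\Z})\to\Phi\kr|_{\mathrm{Sm}_{\F_p}}.
\]
The source is the motivic localization of the presheaf obtained by left Kan extension from smooth $\Z$-algebras. This presheaf agrees with the target on henselian local rings by Lemma \ref{kan}(3).
\end{proof}

The use of semilocal simplices in the next proof follows Levine's computation of $s_0\KGL$ \cite{Lev} and its variants in \cite{BF}.

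\begin{lem}\label{fieldslice}
Over a prime field $k$, the restriction $(s_0\bKR^c)^{\Z/2}\to s_0\KGL$ is an equivalence.
\end{lem}
\begin{proof}
The fiber is a module over $s_0(\mathbf 1)=\MZ$. So if $k$ is finite, a transfer argument reduces the claim to the maximal pro-$3$ and pro-$5$ extensions of $k$. We may therefore work over an infinite perfect field and use Recollection \ref{fieldfacts}(1).

Put $R_m:=\cO(\widehat\Delta^m_F)$, and let $U_d$ be the scheme of invertible symmetric $d\times d$ matrices. The $\Z/2$-spectrum $\bKR^c(R_m)$ is connective by Recollection \ref{SH}(1), so it is $\tau_{\geq0}\KR(R_m)$ by Recollection \ref{KR}(4). Finitely generated projective $R_m$-modules are free. By Recollection \ref{KR}(3), the restriction map on $R_m$ is therefore the group completion of
\begin{equation}\label{monoids}
\coprod_{d\geq0}U_d(R_m)_{h\GL_d(R_m)}\to\coprod_{d\geq0}B\GL_d(R_m).
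\end{equation}

The simplicial ring $R_\bullet$ has $\pi_0=0$, since a coordinate on $\widehat\Delta^1_F$ joins $0$ and $1$. Hence it is a contractible Kan complex. Let $U\subset\A^N_F$ be open with $U(F)\neq\emptyset$. The closed points of $\widehat\Delta^m_F$ are its vertices, so $U(R_\bullet)$ is the full subcomplex of $R_\bullet^N$ on the vertex set $U(F)$. It is thus contractible too. This applies to $U_d$ and $\GL_d$ in every characteristic. So \eqref{monoids} realizes to the identity of $\N$. To conclude, use that group completion commutes with geometric realization.
\end{proof}

As in \cite{Bac22}, we determine slices over $\Z$ from their fibers.

\begin{prop}\label{slices}
We have $x^*f_n\bKR^c_\Z\simeq f_n\bKR^c_{\F_p}$ for all $n$. Over $\Z$ we have
\[
s_n\bKR^c\simeq\G^n\wedge\Sigma^{n\sigma}(\ul\Z\otimes_\Z\MZ),
\qquad
\omega s_n\bKR^c\simeq\Sigma^{n+n\sigma}\iota\Z(n)^{\cl}.
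\]
\end{prop}
\begin{proof}
Let $N$ be the fiber of $(s_0\bKR^c_\Z)^{\Z/2}\to s_0\KGL=\MZ$. It is a $0$-slice, and it vanishes over $\Q$ by Lemma \ref{fieldslice}. Hence over $\Z_{(p)}$ we have $N\simeq x_*x^*N$, so that
\[
(\G^{-1}\wedge x^*N)(X_{\F_p})\simeq(\G^{-1}\wedge N)(X)=0
\]
for all smooth $\Z_{(p)}$-schemes $X$. Every smooth $\F_p$-scheme is locally of the form $X_{\F_p}$, and $x^*N$ is effective. So $x^*N$ is a $0$-slice. Since $x^*\MZ$ is one as well, the values of $x^*s_0\bKR^c$ are $0$-slices. By \eqref{bott} we have
\begin{equation}\label{sliceperiod}
s_n\bKR^c\simeq\G^n\wedge\Sigma^{n\sigma}s_0\bKR^c,
\end{equation}
so the values of $x^*s_n\bKR^c$ are $n$-slices for all $n$.

Now $\bKR^c/f_n\bKR^c$ is a filtered colimit of finite extensions of the $s_m\bKR^c$ with $m<n$. Therefore $f_n$ kills its pullback to $\F_p$. Since $x^*f_n\bKR^c$ is $n$-effective, Lemma \ref{basechange} gives the first claim. Lemma \ref{fieldslice} then shows $x^*N=0$ for all $p$, so $N=0$.

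Thus $s_0\bKR^c$ takes values in the full subcategory of finite sums of copies of $\MZ$. Because $\MZ=s_0(\mathbf 1)$, its endomorphism spectrum is $\MZ(\Z)=\rH\Z$. So $-\otimes_\Z\MZ$ identifies this subcategory with the ordinary category of finitely generated free abelian groups. Hence $s_0\bKR^c$ comes from an ordinary Mackey functor with both values $\Z$ and invertible restriction. This Mackey functor is $\ul\Z$, and \eqref{sliceperiod} finishes the proof.
\end{proof}

\begin{lem}\label{purity}
We have $x^!f_n\kw_\Z\simeq\Sigma^{-1}f_{n-1}\kw_{\F_p}$.
\end{lem}
\begin{proof}
Every finitely generated field $F$ over $\F_p$ has the form $V/p$ for an ind-smooth henselian discrete valuation ring $V$, and $(x^!E)(F)=\fib(E(V)\to E(V[1/p]))$. Apply Lemma \ref{zerospace} to $V$ and $V[1/p]$, and use the periodicity under $\G$ and Recollection \ref{SH}(1). This shows that $x^!\kw$ is $(-1)$-connective and that $x^!\tau_{<0}\KW$ is $(-2)$-truncated. Hence $x^!\kw=\tau_{\geq-1}x^!\KW$.

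By Lemma \ref{basechange}, the purity map of $\kw$ is therefore $\tau_{\geq-1}$ of the purity map of $\KW$. As $\KW=\cofib(\KGL_{h\Z/2}\to\KQ)$ is pure, so is $\kw$. By Proposition \ref{slices}, $\kw/f_n\kw$ is built from shifts and twists of $\MZ$ by colimits and extensions. Hence $f_n\kw$ is pure, and
\[
x^!f_n\kw_\Z\simeq\Sigma^{-1}\G^{-1}\wedge f_n\kw_{\F_p}\simeq\Sigma^{-1}f_{n-1}\kw_{\F_p}.\qedhere
\]
\end{proof}

\section{Real $K$-theory of henselian local rings}

\begin{const}\label{lisse}
For $n\geq0$, let $\Fil_n\kr$ be the Nisnevich sheafification of the left Kan extension of $\omega f_n\bKR^c$ from smooth algebras to all rings. We put $\ell_n:=\Phi\Fil_n\kr$. By Lemmas \ref{zerospace} and \ref{kan}(3), we have $\Fil_0\kr\simeq\kr$. The underlying filtration is $\Fil^{\lis}_\bullet K$. Proposition \ref{slices} and Lemma \ref{bredon}(1) give
\begin{equation}\label{graded}
\gr^n\kr\simeq\Sigma^{n+n\sigma}\iota\Z(n)^{\lis},
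\qquad
\ell_n/\ell_{n+1}\simeq\bigoplus_{j\geq0}\Z(n)^{\lis}/2[n+2j].
\end{equation}

On a henselian local ring $A$, these sheaves can be computed by a henselian resolution, see Lemma \ref{kan}(2). By Recollection \ref{SH}(2),(3), it follows that $i^*\Fil_n\kr(A)$ is $(n-1)$-connective and that $\ell_0(A)/\ell_n(A)$ is connective. Hence $\ell_n(A)$ is $(-1)$-connective.
\end{const}

Our task is to improve the last estimate. For a field $F$, we form $(f_n\kw)(F)$ over the prime field.

\begin{lem}\label{fields}
Let $F$ be a field, and let $n\geq0$.
\begin{enumerate}
\item[\textup{(1)}] If $\operatorname{char}F=2$ and $\dim_F\Omega^1_F\leq c$, then $(f_n\kw)(F)=0$ for $n>c$.
\item[\textup{(2)}] If $\operatorname{char}F\neq2$, then $\lim_n\pi_i(f_n\kw)(F)=0$ for all $i$.
\item[\textup{(3)}] If $\operatorname{char}F\neq2$ and $\vcd_2(F)\leq c$, then the map
\[
\pi_i(f_{n+2i+2}\kw/2)(F)\to\pi_i(f_n\kw/2)(F)
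\]
vanishes for $n>c$ and $i\geq0$. If $F$ is also non-real, then $(f_n\kw)(F)$ is $(n-c)$-connective.
\end{enumerate}
\end{lem}
\begin{proof}
The nonzero homotopy modules of $\kw$ are copies of $\bW$. They lie in the nonnegative degrees divisible by $4$, or by $2$ in characteristic $2$, see \cite{CDH3}, \cite{CHN}, and \cite[section 4]{Ron}. As $f_n$ preserves connectivity, only the Postnikov pieces $\Sigma^t(f_n\bW)(F)$ with $0\leq t\leq i$ contribute to $\pi_i$. We use Recollection \ref{fieldfacts}(2) for these pieces, and we refer to \cite{EKM} for the facts on quadratic forms.

(1) We have $[F:F^2]\leq2^c$, so $I^n(F)=0$ for $n>c$.

(2) The composite $f_{n+1}\bW\to f_n\bW\to\G^n\wedge\MZ/2$ is null, as its target is an $n$-slice. So the transition maps vanish on $\pi_i(f_n\bW)(F)$ for $i>0$. Hence the tower $\pi_i(f_n\kw)(F)$ is pro-isomorphic to $0$ or to the tower $I^n(F)$. By the Arason-Pfister Hauptsatz, $\bigcap_nI^n(F)=0$.

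(3) The Milnor conjecture and the Hauptsatz give $I^{c+1}(F(\sqrt{-1}))=0$. So for $n>c$, the group $I^n(F)$ is torsion free and $I^{n+1}(F)=2I^n(F)$ \cite[Corollary 35.27]{EKM}. In this range, every transition map therefore vanishes on the kernel and the cokernel of $2$ on $\pi_*(f_n\bW)(F)$. The composite of two transition maps then vanishes on $\pi_*(f_n\bW/2)(F)$. At most $i+1$ Postnikov pieces contribute, which gives the first claim. If $F$ is non-real, then $\mathrm{cd}_2(F)\leq c$. Hence $I^n(F)=0$ for $n>c$, and $H^{n-i}(F,\Z/2(n))=0$ for $n-i>c$.
\end{proof}

\begin{lem}\label{rigid}
Let $A$ be a henselian local ring whose residue field $k$ has characteristic different from $2$. Then $\ell_n(A)\simeq(f_n\kw)(k)$.
\end{lem}
\begin{proof}
Let $B_\bullet\to A$ be a henselian resolution. Base change gives compatible maps $\ell_n(B_m)\to(f_n\kw)(k)$, and it suffices to show that these are equivalences. For $n=0$, both sides have homotopy groups $W(B_m)\cong W(k)$ in the nonnegative degrees divisible by $4$, and no others. By Proposition \ref{slices}, the maps on graded pieces are sums of shifts of $\Z(n)^{\cl}(B_m)/2\to\Z(n)^{\cl}(k)/2$. Both terms are $\tau_{\geq-n}R\Gamma_{\text{\'et}}(k,\Z/2)$ by \cite[Theorem 1.2]{Gei} and the norm residue theorem. We conclude by induction on $n$.
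\end{proof}

There is no such rigidity in residue characteristic $2$. In the next lemma, $B$ need not be noetherian, and nothing is assumed about the cohomological dimension of $\Frac(B)$.

\begin{lem}\label{indsmooth}
Let $B$ be an ind-smooth henselian local ring of residue characteristic $2$ such that $\Omega^1_{B/2}$ is finitely generated. Then for each $i$, we have $\pi_i\ell_n(B)=0$ for $n\gg0$.
\end{lem}
\begin{proof}
Suppose that $\Omega^1_{B/2}$ has $c$ generators. Consider the exact sequence
\[
\pi_i(x^!f_n\kw)(B/2)\to\pi_i\ell_n(B)\to\pi_i(f_n\kw)(B[1/2]).
\]
By Lemmas \ref{injective} and \ref{purity}, the first group injects into $\pi_{i+1}(f_{n-1}\kw)(\Frac(B/2))$. This vanishes for $n>c+1$ by Lemma \ref{fields}(1). Using Lemma \ref{injective} again, we see that $\pi_i\ell_n(B)$ injects into $\pi_i(f_n\kw)(\Frac(B))$ for these $n$. Lemma \ref{fields}(2) yields $\lim_n\pi_i\ell_n(B)=0$.

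On the other hand, for $n>c$ we have $\Z(n)^{\cl}(B)/2\simeq\Z_2(n)(B)/2$ by \eqref{synseq}. By \eqref{graded} and Lemma \ref{synbound}, $\ell_n(B)/\ell_{n+1}(B)$ is then $(n-c-2)$-connective. So the tower $\pi_i\ell_n(B)$ is eventually constant, and hence eventually zero.
\end{proof}

A ring $A$ need not have a resolution by rings as in Lemma \ref{indsmooth}. We get around this by proving a uniform bound for the finite subcomplexes of a resolution.

\begin{prop}\label{dyadic}
Let $A$ be a henselian local ring with residue field $k$ of characteristic $2$. Assume that $A/2$ is generated by $c$ elements as an algebra over its subring of squares. Then $\ell_n(A)$ is $(n-c-2)$-connective for all $n$.
\end{prop}
\begin{proof}
We may assume $n>c$. Lift the generators to $y_1,\ldots,y_c\in A$. For each $a\in A$, choose an expression
\[
a=2a'+\sum_{\epsilon\in\{0,1\}^c}y^\epsilon a_\epsilon^2.
\]
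Let $P:=\Z[Y_1,\ldots,Y_c][X_a:a\in A]$, which maps onto $A$ by $Y_j\mapsto y_j$ and $X_a\mapsto a$. The formulas
\[
\psi(Y_j):=Y_j,\qquad\psi(X_a):=2X_{a'}+\sum_\epsilon Y^\epsilon X_{a_\epsilon}^2
\]
define an endomorphism of $P$ over $A$. Let $B$ be the henselization of $\colim(P\xrightarrow\psi P\xrightarrow\psi\cdots)$ at the kernel of the map to $k$. Then $B$ is ind-smooth, $B\to A$ is surjective, and $\Omega^1_{B/2}$ is generated by $dY_1,\ldots,dY_c$.

Choose a free simplicial $B$-algebra resolution of $A$ with no generators in degree $0$. It is a filtered union of free simplicial subalgebras with finitely many nondegenerate generators. Henselizing degreewise, we obtain a henselian resolution $B_\bullet=\colim_\alpha B_\bullet^\alpha$ of $A$, see Lemma \ref{kan}(1). Here $B_0^\alpha=B$, and each $B_m^\alpha$ has residue field $k$ and satisfies the hypotheses of Lemma \ref{indsmooth}. Put $T_n^\alpha:=|\ell_n(B_\bullet^\alpha)|$, so that $\ell_n(A)\simeq\colim_\alpha T_n^\alpha$.

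Fix $\alpha$ and $i$. Since all $\ell_n(B_m^\alpha)$ are $(-1)$-connective, only the terms with $m\leq i+1$ contribute to $\pi_iT_n^\alpha$. So Lemma \ref{indsmooth} shows that
\begin{equation}\label{eventually}
\pi_iT_N^\alpha=0\quad\text{for }N\gg0.
\end{equation}

Let $A^\alpha$ be the animated ring $|B_\bullet^\alpha|$. For $N>c$ we have $\Omega_k^N=0$. Hence \eqref{graded} and Recollection \ref{syn} give
\[
T_N^\alpha/T_{N+1}^\alpha\simeq\bigoplus_{j\geq0}\Z_2(N)(A^\alpha)/2[N+2j].
\]
As $\pi_0A^\alpha$ is a quotient of $B$, Lemma \ref{synbound} shows that this is $(N-c-2)$-connective, independently of $\alpha$. So if $i<n-c-2$, then $\pi_iT_N^\alpha\to\pi_iT_n^\alpha$ is surjective for all $N\geq n$. By \eqref{eventually}, $\pi_iT_n^\alpha=0$. Take the colimit over $\alpha$ to conclude.
\end{proof}

We write $\kr(A;\Z_p)$ for the $p$-completion of $\kr(A)$.

\begin{thm}\label{padic}
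Let $A$ be a henselian local ring with residue field $k$ of characteristic $p$. If $p=2$, assume that the Frobenius of $A/2$ is finite. Then $\kr(A;\Z_p)$ has a natural filtration with
\[
\gr^n\kr(A;\Z_p)\simeq\Sigma^{n+n\sigma}\iota\lim_\nu\tau_{\geq-n}\big(\Z_p(n)(A)/p^\nu\big),
\]
and the connectivity of $\Fil_n$ tends to infinity with $n$. If $k$ is perfect and $n\geq1$, the graded piece is $\Sigma^{n+n\sigma}\iota\Z_p(n)(A)$. For any $k$ and any proper ideal $J$, the fiber of $\kr(A;\Z_p)\to\kr(A/J;\Z_p)$ has a complete filtration with graded pieces
\[
\Sigma^{n+n\sigma}\iota\,\fib\big(\Z_p(n)(A)\to\Z_p(n)(A/J)\big).
\]
\end{thm}
\begin{proof}
We take the $p$-completion of $\Fil_\bullet\kr(A)$. Realizing \eqref{synseq} along a henselian resolution gives the same cofiber sequence for $A$, with $\Z(n)^{\lis}(A)/p^\nu$ as its first term. This term is $(-n)$-connective, and the third term only depends on $k$. So the descriptions of the graded pieces follow from \eqref{graded}.

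We know that $i^*\Fil_n\kr(A)$ is $(n-1)$-connective, so it remains to consider $\ell_n(A)$. For $p=2$, use Proposition \ref{dyadic}. For odd $p$, the group $W(k)$ is killed by $4$. Hence $\ell_0(A)/p=0$ by Lemma \ref{rigid}, and then $\ell_n(A)/p=0$ by \eqref{graded}.
\end{proof}

Let $P^m_m$ denote the $m$th equivariant slice. We refer to \cite[section 3]{HP} for these slices and for very even $\Z/2$-spectra.

\begin{cor}\label{slicescor}
\leavevmode
\begin{enumerate}
\item[\textup{(1)}] Let $A$ be a henselian local ring which is perfectoid, or more generally quasiregular semiperfectoid. If $K_{2n-1}(A;\Z_p)=0$ for all $n\geq1$, then $\kr(A;\Z_p)$ is very even.
\item[\textup{(2)}] Let $A$ be a nonzero finite quotient of the ring of integers in a finite extension of $\Q_p$, e.g.\ $A=\Z/p^e$. Let $Y$ be the fiber of $\kr(A;\Z_p)\to\rH\ul{\Z_p}$. Then the only possibly nonzero equivariant slices of $\Sigma^2Y$ are
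\begin{align*}
P_{2n}^{2n}\Sigma^2Y&\simeq\Sigma^{n+n\sigma}\rH\ul{K_{2n-2}(A;\Z_p)}&&(n\geq2),\\
P_{2n+1}^{2n+1}\Sigma^2Y&\simeq\Sigma^{n+1+n\sigma}\rH\ul{K_{2n-1}(A;\Z_p)}&&(n\geq1).
\end{align*}
\end{enumerate}
\end{cor}
\begin{proof}
In both cases Theorem \ref{padic} applies, and the residue field is perfect. Let $n\geq1$. In case (1), $\Z_p(n)(A)$ has cohomology in degrees $0$ and $1$ only \cite{BMS19}. The underlying spectral sequence degenerates, so the group in degree $1$ is $K_{2n-1}(A;\Z_p)=0$. In case (2), the cohomology lies in degrees $1$ and $2$. It is $K_{2n-1}(A;\Z_p)$ and $K_{2n-2}(A;\Z_p)$ respectively, except that $H^2(\Z_p(1)(A))=0$ \cite{AKN}.

For an abelian group $M$, the $\Z/2$-spectra $\Sigma^{n+n\sigma}\rH\ul M$ and $\Sigma^{n+1+n\sigma}\rH\ul M$ are equivariant slices of dimensions $2n$ and $2n+1$. Refine the filtration by the Postnikov towers of the complexes $\Z_p(n)(A)$. On $\kr(A;\Z_p)$ in case (1), and on $\Sigma^2Y$ in case (2), the layers are then equivariant slices of increasing dimension. The connectivity of the terms tends to infinity, so this is the equivariant slice filtration.
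\end{proof}

\begin{exm}
For $A$ as in Corollary \ref{slicescor}(2) and $p=2$, consider the $2$-adic symplectic $K$-theory $K\mathrm{Sp}=\tau_{\geq0}\GW^{[2]}$. By Lemma \ref{bredon}(2), its graded pieces in weights $1$, $2$, and $3$ are $0$, $\Z_2(2)(A)[4]$, and $\Z_2(3)(A)/2[5]$. The later ones are $4$-connective. Hence there is an exact sequence
\[
0\to K_4(A;\Z_2)/2\to K\mathrm{Sp}_3(A;\Z_2)\to K_3(A;\Z_2)\to0.
\]
\end{exm}

\section{Real $K$-theory of singular schemes}

The proof of Theorem \ref{intro1} uses a diagram
\begin{equation}\label{zigzag}
\KR\leftarrow\kr\to\widehat{\kr}\to\KR^{\mot},
\end{equation}
where $\widehat\kr:=\lim_n\kr/\Fil_n\kr$. We treat the three maps as follows.
\begin{enumerate}
\item The left map was considered in Lemma \ref{cover}.
\item For the middle map, Proposition \ref{complete} globalizes the estimates of the previous section.
\item The right map replaces $\Z(n)^{\lis}$ by $\Z(n)$. This can change the homotopy groups of the graded pieces in positive degrees, so we cannot argue one weight at a time. Instead, Lemma \ref{comparison} treats the homotopy fixed points and the functor $\Psi$ separately.
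\end{enumerate}

\begin{const}\label{KRmot}
Let $Q_n$ be the pro-cdh sheafification of $\kr/\Fil_n\kr$ on schemes of finite type over $\Z$, extended to a finitary presheaf on qcqs schemes. We set
\[
\KR^{\mot}:=\lim_nQ_n,\qquad\Fil_n\KR^{\mot}:=\fib(\KR^{\mot}\to Q_n).
\]
This filtration is complete, and there is a filtered map $\widehat\kr\to\KR^{\mot}$. Sheafification is exact and is computed valuewise on Mackey functors, so it commutes with $\Sigma^\sigma$ and $\iota$. Hence \eqref{graded} and Recollection \ref{bouis}(3) give
\begin{equation}\label{motgraded}
\gr^n\KR^{\mot}\simeq\Sigma^{n+n\sigma}\iota\Z(n).
\end{equation}

The presheaf $K/\Fil_n^{\mot}K$ is a finite extension of finitary pro-cdh sheaves. So the filtered map of Recollection \ref{bouis}(1) induces a map of towers $i^*Q_n\to K/\Fil_n^{\mot}K$, and this is an equivalence on the layers. Therefore $i^*\KR^{\mot}(X)\simeq K(X)$ as filtered spectra whenever $X$ has finite valuative dimension.
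\end{const}

\begin{prop}\label{complete}
Let $X$ be admissible. Then $\kr(X)\to\widehat\kr(X)$ is an equivalence after applying $i^*$, and an equivalence modulo $2$. If $X$ is non-real, it is an equivalence.
\end{prop}
\begin{proof}
The Krull dimension $d$ of $X$ is finite, and $i^*\Fil_n\kr(X)$ is $(n-1-d)$-connective. This gives the first claim. It also shows that $\lim_n(i^*\Fil_n\kr(X))_{h\Z/2}=0$, whence
\[
\lim_n\Fil_n\kr(X)^{\Z/2}\simeq\lim_n\ell_n(X).
\]

Choose a bound $c$ for $\vcd_2$ of the residue fields of characteristic different from $2$. Enlarging $c$, we may cover $X\otimes\F_2$ by affine opens whose rings are generated by $c$ elements over their squares. Both conditions are inherited by \'etale $X$-schemes, the second because the relative Frobenius of an \'etale map is an isomorphism. So they hold for the henselian local ring $A$ at any point of the Nisnevich site of $X$.

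If $X$ is non-real, then $\ell_n(A)$ is $(n-c-2)$-connective by Lemmas \ref{fields}(3) and \ref{rigid} and Proposition \ref{dyadic}. Hence $\ell_n(X)$ is $(n-c-2-d)$-connective, and the limit vanishes. In general, the same results show that
\[
\pi_i(\ell_{n+2i+2}(A)/2)\to\pi_i(\ell_n(A)/2)
\]
is zero for $i\geq-1$ and $n>c+i+2$. So each tower of homotopy sheaves of $\ell_n/2$ on $X$ is pro-zero. The descent spectral sequence has at most $d+1$ columns. Hence each tower $\pi_i(\ell_n(X)/2)$ is pro-zero, and $\lim_n\ell_n(X)/2=0$.
\end{proof}

\begin{lem}\label{comparison}
Let $X$ be a qcqs scheme of finite valuative dimension, and let $Y$ be the cofiber of $\widehat\kr(X)\to\KR^{\mot}(X)$. Then $(\Sigma^{r-r\sigma}Y)^{\Z/2}$ is $(e(r)-1)$-truncated.
\end{lem}
\begin{proof}
As in the previous proof, $i^*\widehat\kr(X)\simeq i^*\kr(X)$. By Construction \ref{KRmot}, $i^*Y$ is therefore the value at $X$ of the Nisnevich sheaf $\tau_{<0}K$. So $i^*Y$ is $(-1)$-truncated, and hence so is $(\Sigma^{r-r\sigma}Y)^{h\Z/2}$.

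Let $C_n$ be the cofiber of $\Z(n)^{\lis}\to\Z(n)$. By Recollection \ref{bouis}(2), this finitary Nisnevich sheaf is $(-n-1)$-truncated on henselian local rings, and thus on $X$. The $\Z/2$-spectrum $Y$ has a complete filtration with graded pieces $\Sigma^{n+n\sigma}\iota C_n(X)$. Since $\Psi$ preserves limits, Lemma \ref{bredon}(3) shows that $\Psi Y$ is $(-3)$-truncated. The fiber sequence
\[
\Sigma^r\Psi Y\to(\Sigma^{r-r\sigma}Y)^{\Z/2}\to(\Sigma^{r-r\sigma}Y)^{h\Z/2}
\]
finishes the proof.
\end{proof}

\begin{thm}\label{main}
For every qcqs scheme $X$, the filtration on $\KR^{\mot}(X)$ is complete with graded pieces $\Sigma^{n+n\sigma}\iota\Z(n)(X)$. If $X$ is admissible, then it refines the motivic filtration on $K(X)$, and \eqref{zigzag} induces isomorphisms
\[
\pi_i(\GW^{[r]}(X)/2^\nu)\cong\pi_i\big(\Sigma^{r-r\sigma}\KR^{\mot}(X)/2^\nu\big)^{\Z/2}
\]
for $r\in\Z$, $\nu\geq1$, and $i>e(r)$. If $X$ is moreover non-real, then \eqref{zigzag} induces an equivalence
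\[
\tau_{\geq e(r)}\GW^{[r]}(X)\simeq\tau_{\geq e(r)}\big(\Sigma^{r-r\sigma}\KR^{\mot}(X)\big)^{\Z/2}.
\]
\end{thm}
\begin{proof}
The claims about the filtration were shown in Construction \ref{KRmot}. Apply $(\Sigma^{r-r\sigma}(-))^{\Z/2}$ to \eqref{zigzag}. By Lemmas \ref{cover} and \ref{comparison}, the outer maps have $(e(r)-1)$-truncated cofibers. They are therefore isomorphisms on $\pi_i$ for $i\geq e(r)$, and on $\pi_i(-/2^\nu)$ for $i>e(r)$. Proposition \ref{complete} deals with the middle map.
\end{proof}

Together with Lemma \ref{bredon}(2), this yields the conditionally convergent spectral sequence described in the introduction.

\begin{cor}\label{procdh}
Let $X$ be noetherian, admissible, and non-real. Let $X'\to X$ be a proper map which is an isomorphism outside a closed subscheme $Z\subset X$. Write $Z_m$ for the infinitesimal thickenings of $Z$, and put $Z'_m:=Z_m\times_XX'$. Then for $r\leq2$, the map
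\[
\GW^{[r]}(X)\to\GW^{[r]}(X')\times_{\lim_m\GW^{[r]}(Z'_m)}\lim_m\GW^{[r]}(Z_m)
\]
is an isomorphism on $\pi_i$ for all $i\geq0$.
\end{cor}
\begin{proof}
All these schemes are of finite type over $X$, so they are admissible and non-real. By \eqref{motgraded} and Recollection \ref{bouis}(3), $\KR^{\mot}$ is a limit of pro-cdh sheaves on noetherian schemes. Hence the corresponding map for $(\Sigma^{r-r\sigma}\KR^{\mot})^{\Z/2}$ is an equivalence. Apply the limit preserving functor $\Omega^\infty$, and use Theorem \ref{main}.
\end{proof}

\begin{rmk}\label{sharp}
The comparison in Theorem \ref{main} cannot hold in all degrees. Indeed, $\KR^{\mot}(\F_2)$ is connective, whereas $\GW^{[0]}_{-4}(\F_2)=\Z/2$ is detected by the Arf invariant.

The hypotheses on $X$ cannot simply be dropped either. For a field $F$, the filtration on $\pi_0\ell_0(F)=W(F)$ is the $I$-adic one, so the completed theory only sees the $I$-adic completion of $W(F)$. This differs from $W(F)$ for the real numbers. It also differs for the non-admissible field $\F_2(t_1,t_2,\ldots)$, whose Witt ring is countable and has $I^n\neq I^{n+1}$ for all $n$.
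\end{rmk}

\appendix

\section{Henselian resolutions and left Kan extensions}

This appendix proves the facts on left Kan extensions used above. The method is due to Mathew, see \cite[appendix A]{EHKSY}, and part (3) below is a special case of a result of \cite{HL}. For a functor $F$ from smooth algebras to spectra or $\Z/2$-spectra, let $\Lan F$ be its left Kan extension to all rings. A \emph{henselian resolution} of a henselian local ring $A$ is a weak equivalence of simplicial rings $B_\bullet\to A$ in which each $B_m$ is ind-smooth and henselian local.

\begin{lem}\label{kan}
Let $A$ be a henselian local ring.
\begin{enumerate}
\item[\textup{(1)}] Let $P_\bullet\to A$ be a simplicial resolution by ind-smooth rings, and let $B_m$ be the henselization of $P_m$ at the preimage of the maximal ideal. Then $B_\bullet\to A$ is a henselian resolution.
\item[\textup{(2)}] For every henselian resolution, we have $|F(B_\bullet)|\simeq(\Lan F)(A)$.
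\item[\textup{(3)}] The canonical map $(\Lan(\kr|_{\mathrm{Sm}_\Z}))(A)\to\kr(A)$ is an equivalence.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The ring $\pi_0|B_\bullet|$ is a nonzero quotient of $B_0$, so it is henselian local. By the universal property of henselization, $A\simeq|P_\bullet|\to|B_\bullet|$ is then an isomorphism on $\pi_0$. The cotangent complex of this map is $|\LL_{B_\bullet/P_\bullet}|=0$. Hence it is an equivalence.

(2) Both sides preserve colimits in $F$. So it suffices to show that
\[
\Hom(R,B_\bullet)\to\Hom(R,A)
\]
is a trivial Kan fibration for every smooth algebra $R$. The matching maps of $B_\bullet\to A$ are surjective, and $\Hom(R,-)$ preserves limits. Since maps from $R$ lift along surjections from henselian local rings to nonzero rings, the matching maps stay surjective after applying $\Hom(R,-)$.

(3) By (2), we need to show that $|\kr(B_\bullet)|\simeq\kr(A)$. For a henselian local ring $B$, the spectra $i^*\kr(B)$ and $\kr(B)^{\Z/2}$ are the group completions of
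\[
\coprod_{d\geq0}*_{h\GL_d(B)}\qquad\text{and}\qquad\coprod_{d\geq0}U_d(B)_{h\GL_d(B)},
\]
where $U_d$ is the scheme of invertible symmetric matrices. The schemes $\GL_d$ and $U_d$ are smooth and affine. So by the proof of (2), we have $|\GL_d(B_\bullet)|\simeq\GL_d(A)$ and $|U_d(B_\bullet)|\simeq U_d(A)$. Homotopy orbits and group completion commute with geometric realization, which finishes the proof.
\end{proof}

\end{document}
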